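\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sH}{\mathsf{H}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
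\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\pagestyle{plain}

\title{Arc spaces, Hilbert schemes, and the Schur sector of $\mathcal{N}=4$ super Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a reductive Lie algebra $\g$, the relative cohomology of the current superalgebra $\g[z,\theta_1,\theta_2]$ is the classical limit of the vertex algebra attached to $\mathcal N=4$ super Yang--Mills theory. We compute this cohomology for $\gl_N$ and $\fsl_N$, for every $N$. It is generated by single traces, it embeds in the cohomology of a Cartan subalgebra, and it is free over the ring of invariant polynomials. Its Poincar\'e series in all four gradings is an explicit sum over partitions. In particular, the Schur sector of these theories contains no fortuitous classes.
\end{abstract}

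\maketitle

\section{Introduction}

Let $\g$ be a complex reductive Lie algebra, and let $A=\C[z]\otimes\bigwedge[\theta_1,\theta_2]$. This paper concerns the relative Lie superalgebra cohomology
$$H(\g)=H^*(\g\otimes A,\g),$$
computed with finite sums of homogeneous cochains. Two of its summands are well understood. Omitting $\theta_2$ gives the cohomology determined by Fishel, Grojnowski and Teleman in their proof of the strong Macdonald conjecture \cite{FGT}. Omitting $z$ gives the invariant functions on the derived commuting scheme; see \cite{BFPRW,LNY}. For $\g=\gl_N$, the limit $N\to\infty$ is freely generated by single traces, by the Loday--Quillen--Tsygan theorem \cite{Lo}. At finite $N$ the traces satisfy relations, and these relations may create new cocycles.

In physics, $H(\g)$ is the {\it Schur sector} of $\mathcal N=4$ super Yang--Mills theory. It is a summand of the cohomology of $\g[z_1,z_2,\theta_1,\theta_2,\theta_3]$, which counts $\frac1{16}$-BPS operators at weak coupling \cite{CY}. The larger cohomology does contain classes that fail to extend to large $N$. They are called {\it fortuitous}, and are the candidates for black hole microstates \cite{CLI,CLII}. Chang, Lin and Wu \cite{CLW} asked whether such classes occur in the Schur sector, and found none in low weights.

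We determine $H(\gl_N)$ and $H(\fsl_N)$ for all $N$. Theorem \ref{main} says that $H(\gl_N)$ is generated as a differential algebra by $2N(N+1)$ single traces, so there are no fortuitous classes. It also says that restriction to the diagonal matrices is injective, that $H(\gl_N)$ is free over $\cO(\gl_N)^{\mathrm{GL}_N}$, and that its Poincar\'e series is
\begin{equation}\label{series}
\cP_N=\sum_{\ell(\lambda)\leq N}u^{|\lambda|}\prod_{\square\in\lambda}\frac{(1+vq^{a+1}t^{l})(1+v^{-1}q^{a}t^{l+1})}{(1-q^{a+1}t^{l})(1-q^{a}t^{l+1})}\ \prod_{i=1}^N\frac{(-vq^{\lambda_i+1}t^{N-i};q)_\infty}{(q^{\lambda_i}t^{N-i+1};q)_\infty}.
\end{equation}
Here $\lambda$ runs over partitions with at most $N$ parts, $a$ and $l$ are the arm and leg lengths of a box, and $(w;q)_\infty=\prod_{j\geq0}(1-wq^j)$. A class of cohomological degree $p$ and of degrees $n,i,k$ in $z,\theta_1,\theta_2$ contributes $q^nt^iu^kv^{p-i-k}$.

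Our starting point is the method of Linshaw, Schwarz and Song \cite{LSS}. They filter a vertex algebra of invariants, compare its associated graded algebra with invariant functions on an arc space, and lift generators back to the vertex algebra. We apply this to the BRST reduction $\cV(\g)$ of the $\beta\gamma$-system of $\g$, whose associated graded algebra is $H(\g)$. In \cite{LSS} the commutative side is known beforehand. Here it is the unknown, and information passes in both directions. The simplicity of $\cV(\g)$ makes it torsion-free over $R=\cO(\g)^G$. On the commutative side, we identify the algebra generated by traces with local cohomology on Hilbert schemes of spectral curves. This shows that it is free over $R$ and yields \eqref{series}. A map from a free module to a torsion-free module is bijective if it is so in codimension one, and this reduces the problem to $\fsl_2$.

The vertex algebra $\cV(\g)$ was introduced in \cite{BLLPRR}, where it was conjectured to be strongly generated by the multiplets of the Casimir invariants. He \cite{He} recently proved this for $\fsl_N$. It also follows from our results, but we claim no priority for it, or for generation statements arising in that proof. Strong generators need not generate the associated graded algebra, as the orbifolds discussed in \cite{LSS} show, and they do not determine its size. To our knowledge, the Poincar\'e series, the restriction theorem and the freeness are new. The Euler characteristic, which is \eqref{series} at $v=-1$, was computed by Hatsuda \cite{Ha}. The isomorphism $\gr\cV(\g)\cong H(\g)$ rests on K\"ahler identities of Beem and Garner \cite{BG}. Localization over $\Spec R$ is used for other BRST reductions in \cite{ADS}. The Hilbert scheme of $N$ points appears in \cite{AKM}, in the construction of a vertex algebra with the supercharacter of $\cV(\fsl_N)$. Our Hilbert schemes play a different role, since the number of points is the degree in $\theta_2$.

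The results of Sections \ref{secva} and \ref{secgr} on $\cV(\g)$ hold for every reductive $\g$. The geometry in Section \ref{sechilb} is special to type $A$, and we do not determine $H(\g)$ in the other types.

\section{Vertex algebras}\label{secva}

Vertex algebras are allowed to have odd elements, and brackets are supercommutators. We write $a(z)=\sum_n a(n)z^{-n-1}$ and $a\circ_na'=a(n)a'$. Let $G$ be a connected reductive group with Lie algebra $\g$. Fix an invariant form $(\,,)$ on $\g$ which is positive definite on a compact real form, and an orthonormal basis of that real form. The structure constants $f_{ijk}$ are then real and totally antisymmetric.

\begin{example}[Free fields]
Let $\cF$ be the vertex algebra with even generators $X^i,Y^i$ and odd generators $b^i,\eta^i$, for $1\leq i\leq\dim\g$, whose nontrivial operator products are
$$Y^i(z)X^j(w)\sim\delta_{ij}(z-w)^{-1},\qquad b^i(z)\eta^j(w)\sim\delta_{ij}(z-w)^{-2}.$$
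It is the tensor product of a $\beta\gamma$-system and an algebra of symplectic fermions, and it is simple. It lies in a $bc\beta\gamma$-system, with $\eta=\partial c$. We regard $X,Y,b,\eta$ as $\g$-valued fields. The conformal vector
$$L=\tfrac12(Y,\partial X)-\tfrac12(\partial Y,X)-(b,\eta)$$
gives $X,Y$ weight $\frac12$ and $b,\eta$ weight $1$. For a generator $\phi$, let $\phi[r]$ be the mode which lowers weight by $r$. Then
$$\big[Y^i[r],X^j[s]\big]=\delta_{ij}\delta_{r+s,0},\qquad \big[b^i[m],\eta^j[n]\big]=m\,\delta_{ij}\delta_{m+n,0}.$$
As a vector space, $\cF$ is the free supercommutative algebra on the negative modes. The {\it length} of a monomial is its number of factors. The {\it ghost number} is the number of $\eta$'s minus the number of $b$'s, and the {\it charge} is the number of $X$'s minus the number of $Y$'s.
\end{example}

\subsection{The BRST reduction}
We recall the construction of \cite[Sections 3 and 5.3]{BLLPRR}. The currents $[X,Y]$ have twice the critical level, so the zero mode $Q$ of $(c,[X,Y])+\frac12([c,c],b)$ squares to zero. The relative subcomplex is $\cC=\cF^G$, on which
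\begin{equation}\label{brst}
Q=-\sum\frac{f_{ijk}}{n}\,\eta^i[n]X^j[r]Y^k[s]+\sum\frac{f_{ijk}}{2mn}\,\eta^i[m]\eta^j[n]b^k[l].
\end{equation}
In each sum the mode numbers are nonzero and add up to zero. The three factors of each term supercommute, by the antisymmetry of $f_{ijk}$. Since $Q$ is a derivation of all the products $\circ_n$, the cohomology
$$\cV=\cV(\g)=H(\cC,Q)$$
is a vertex algebra. The following elements are $Q$-closed:
\begin{equation}\label{closed}
L,\qquad \tfrac12(Y,Y),\qquad (Y,b),\qquad (Y,\eta),\qquad p(X)\quad\text{for } p\in R=\cO(\g)^G.
\end{equation}
The first four belong to the small $\mathcal N=4$ superconformal algebra.

\begin{lemma}\label{simple}
The vertex algebra $\cV$ is simple.
\end{lemma}

\begin{proof}
For $a,a'\in\cF$ of weight $h$, define a scalar $\langle a,a'\rangle$ by
$$\langle a,a'\rangle\,1=\sum_{j\geq0}\frac1{j!}\,(L_1^ja)\circ_{2h-j-1}a'.$$
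Up to a nonzero factor, this is the invariant bilinear form of $\cF$ \cite{LiI}, and it is nondegenerate because $\cF$ is simple. It is $G$-invariant, so it remains nondegenerate on each weight space of $\cC$. As $Q$ is a derivation which commutes with $L_1$ and kills $1$, we have $\langle Qa,a'\rangle=\pm\langle a,Qa'\rangle$. The weight spaces are finite-dimensional, so the same formula defines a nondegenerate form on each weight space of $\cV$.

A nonzero ideal of $\cV$ is stable under $L_0$, so it contains a nonzero homogeneous $a'$. It then contains $\langle a,a'\rangle 1$ for every $a$ of the same weight, and hence contains $1$.
\end{proof}

\section{Graded and filtered structures}\label{secgr}

Define the {\it order} of a monomial in $\cF$ to be its number of factors of type $Y$ or $b$, and let $\cF_{(k)}$ be spanned by the monomials of order at most $k$. Every Wick contraction removes one such factor. Hence
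$$\cF_{(k)}\circ_n\cF_{(l)}\subset\cF_{(k+l)}\quad(n<0),\qquad \cF_{(k)}\circ_n\cF_{(l)}\subset\cF_{(k+l-1)}\quad(n\geq0).$$
This is a good increasing filtration in the sense of \cite{LiII,LSS}, except that $\cF_{(0)}$ is larger than $\C$. It induces filtrations on $\cC$ and $\cV$ with the same two properties.

The algebra $\gr\cF$ is freely generated by the components of the Taylor coefficients of $\g$-valued series
$$X(z)=\sum_{j\geq0}X_jz^j,\quad Y(z)=\sum_{j\geq0}Y_jz^j,\quad b(z)=\sum_{j\geq0}b_jz^j,\quad c(z)=\sum_{j\geq1}c_jz^j,$$
where $c'(z)=\eta(z)$. Write $Q=Q_1+Q_2$, where $Q_e$ consists of the terms of \eqref{brst} with exactly $e$ positive modes. Then $Q_2$ lowers the order by one. The operator $Q_1$ preserves the order, and it is the derivation
\begin{equation}\label{classical}
Q_1X=[c,X],\quad Q_1Y=[c,Y],\quad Q_1b=[X,Y]+[c,b],\quad Q_1c=\tfrac12[c,c].
\end{equation}
Thus $(\gr\cC,Q_1)$ is the Chevalley--Eilenberg complex of $\g\otimes A$ relative to $\g$, and its cohomology is $H(\g)$. Geometrically, the $b_j$ impose the equations of the arc space of the commuting scheme, and the $c_j$ compute derived invariants for the arc group $G_\infty$. The gradings in \eqref{series} are given by the weights
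\begin{equation}\label{weights}
X_j:\ tq^j,\qquad Y_j:\ uq^j,\qquad b_j:\ v^{-1}tuq^j,\qquad c_j:\ vq^j.
\end{equation}
A monomial of weight $q^nt^iu^kv^g$ has order $k$, ghost number $g$, charge $i-k$, length $i+k+g$, and conformal weight $n+\frac12(i+k)$.

The next theorem is a case of the Hodge theory of \cite{BG}. We include its short proof.

\begin{thm}\label{hodge}
There is an isomorphism of differential algebras $\gr\cV(\g)\cong H(\g)$.
\end{thm}

\begin{proof}
The spectral sequence of the filtered complex $\cC$ starts from $H(\g)$ and converges to $\gr\cV$. It is therefore enough to show that $Q$ and $Q_1$ have cohomology of the same dimension in each conformal weight.

The group $\mathrm{SL}_2$ acts on $\cC$ through its action on the pair $(b,\eta)$. The commutator of $Q$ with the raising operator $b\mapsto\eta$ is
$$\sum_{m+n+l=0}\frac{f_{ijk}}{2mn}\,\eta^i[m]\eta^j[n]\eta^k[l].$$
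This vanishes, because $\sum_{i,j,k}f_{ijk}\eta^i[m]\eta^j[n]\eta^k[l]$ is symmetric in $m,n,l$ and $\frac1{mn}+\frac1{nl}+\frac1{lm}=0$. So $Q$ is a highest weight vector in a two-dimensional representation. Every element of that representation squares to zero on $\cC$, since $Q$ does.

Put $\bar X=Y$, $\bar Y=-X$, $\bar\eta=b$, $\bar b=-\eta$. Let $\bar Q=\bar Q_1+\bar Q_2$ be obtained from \eqref{brst} by replacing each $\phi$ with $\bar\phi$. The substitution in $X,Y$ does not change \eqref{brst}, so $\bar Q$ lies in the above representation, and $[Q,\bar Q]=0$. Both $Q_e$ and $\bar Q_e$ change length by $3-2e$, so
\begin{equation}\label{kahler}
[Q_1,\bar Q_1]=[Q_2,\bar Q_2]=0,\qquad [Q_1,\bar Q_2]+[Q_2,\bar Q_1]=0.
\end{equation}

The Fock space $\cF$ has a positive definite Hermitian form such that $\phi[-s]^\dagger=\bar\phi[s]$ and $\phi[s]^\dagger=-\bar\phi[-s]$ for $s>0$. Take the adjoint of a term of $Q_e$. The positive modes contribute a factor $(-1)^e$. There is one further sign. In the first sum of \eqref{brst} it comes from replacing $n$ by $-n$, and in the second it comes from reversing three odd factors. Hence $Q_1^\dagger=\bar Q_2$ and $Q_2^\dagger=-\bar Q_1$. Now \eqref{kahler} gives
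$$[Q,Q^\dagger]=2[Q_1,Q_1^\dagger].$$
The two differentials thus have the same harmonic space.
\end{proof}

Choose homogeneous free generators $p_1,\dots,p_r$ of $R$. The operators $p_i(X)(-1)$ commute, and we make $\cV$ an $R$-module by letting $p_i$ act as $p_i(X)(-1)$. Each $\cV_{(k)}$ is a submodule. The induced action on $H(\g)$ is multiplication by $p_i(X_0)$.

\begin{lemma}\label{torsionfree}
The $R$-module $\cV$ is torsion-free.
\end{lemma}

\begin{proof}
For $a\in\cV_{(k)}$, we have
$$[p_i(X)(-1),a(n)]=\sum_{j\geq0}(-1)^j\,(p_i(X)\circ_ja)(n-j-1),$$
and $p_i(X)\circ_ja\in\cV_{(k-1)}$. By induction, $a(n)$ is a differential operator of order at most $k$ on the $R$-module $\cV$. So if $p\in R$ kills $w\in\cV$, then $p^{k+1}$ kills $a(n)w$. It follows that the torsion submodule is an ideal of $\cV$. It does not contain $1$, since $p(X_0)\neq0$ in $H(\g)$ for $p\neq0$. By Lemma \ref{simple}, it is zero.
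\end{proof}

\subsection{Restriction to Levi subalgebras}
Let $\fc=\Spec R$. Let $G'\subset G$ be a Levi subgroup with Lie algebra $\fl$, and let $\fl'\subset\fl$ be the open set where $\ad\xi$ is invertible on $\fl^\perp$. Put $R_\fl=\cO(\fl)^{G'}$ and $R'=\cO(\fl')^{G'}$. Then $R'$ is a localization of $R_\fl$, it is \'etale over $R$, and
\begin{equation}\label{luna}
\Spec R'\times_\fc\g\cong G\times_{G'}\fl'.
\end{equation}
We need this standard fact only for $\gl_N$ and $\fsl_N$. There a point of $\Spec R'$ is a factorization of the characteristic polynomial into pairwise coprime factors of given degrees, and \eqref{luna} is the corresponding decomposition of $\C^N$.

\begin{lemma}\label{levi}
Restriction of cochains induces an isomorphism
$$R'\otimes_RH(\g)\cong R'\otimes_{R_\fl}H(\fl).$$
\end{lemma}

\begin{proof}
Let $E$ be the free supercommutative algebra on the components of all the variables other than $X_0$. By \eqref{luna},
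$$R'\otimes_R\gr\cC\cong(\cO(\fl')\otimes E)^{G'},$$
and $Q_1$ is $\cO(\fl')$-linear on $\cO(\fl')\otimes E$. Filter by polynomial degree in $E$. This filtration is finite once the degrees in $q$ and $u$ are fixed. By \eqref{classical}, the associated graded differential is
$$X_j\mapsto[c_j,X_0],\qquad b_j\mapsto[X_0,Y_j],\qquad Y_j\mapsto0,\qquad c_j\mapsto0.$$
For $X_0\in\fl'$, it preserves the $\fl$-components and the $\fl^\perp$-components of the variables, and it is acyclic on the span of the latter. So setting the $\fl^\perp$-components equal to zero is a quasi-isomorphism. It remains one after taking $G'$-invariants. Finally, $R'$ is flat over both $R$ and $R_\fl$.
\end{proof}

\subsection{Trace classes}
Let $D_1,D_2,D_3$ be the zero modes of $\frac12(Y,Y)$, $(Y,b)$, $(Y,\eta)$. By \eqref{closed} they act on $\cV$. They induce derivations of $H(\g)$ which commute with $\partial$ and with restriction. On the generating series their nonzero values are
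$$D_1X=Y,\qquad D_2X=b,\quad D_2\eta=Y',\qquad D_3X=\eta,\quad D_3b=-Y'.$$
Let $T(\g)\subset H(\g)$ be the differential subalgebra generated by the classes
\begin{equation}\label{traces}
D_3^{\epsilon}D_2^{\epsilon'}D_1^n\,p(X),\qquad p\in R,\quad n\geq0,\quad \epsilon,\epsilon'\in\{0,1\}.
\end{equation}
By the Leibniz rule, it suffices to let $p$ run over any set of generators of $R$.

For $\g=\gl_N$ we may take $p(X)=\tr X^a$ with $1\leq a\leq N$, and then \eqref{traces} is a single trace. It vanishes unless $n\leq a$ for $\epsilon=\epsilon'=0$, and $n\leq a-1$ otherwise. Also, $D_3D_2D_1^{a-1}\tr X^a$ is a multiple of $\partial\tr Y^a$. This leaves $4a$ generators for each $a$, and $2N(N+1)$ in all. We abbreviate $H_N=H(\gl_N)$ and $T_N=T(\gl_N)$. If $\fz$ is the center of $\gl_N$, then choosing generators of $R$ adapted to $\gl_N=\fsl_N\oplus\fz$ gives
\begin{equation}\label{center}
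H_N=H(\fsl_N)\otimes H(\fz),\qquad T_N=T(\fsl_N)\otimes H(\fz).
\end{equation}

\section{Arc spaces and Hilbert schemes}\label{sechilb}

In this section $\g=\gl_N$, and $\h$ consists of the diagonal matrices. We identify $\fc$ with the space of monic polynomials of degree $N$. The algebra $H(\h)$ is freely generated by the Taylor coefficients $x_{i,j},y_{i,j},b_{i,j},\eta_{i,j}$ of the diagonal entries $x_i(z),y_i(z),b_i(z),\eta_i(z)$. Let $B_N\subset H(\h)$ be the image of $T_N$ under restriction. The aim of the section is the following result.

\begin{thm}\label{free}
The algebra $B_N$ is a free graded $R$-module, and its Poincar\'e series is $\cP_N$.
\end{thm}

Write $d=D_3$. By Newton's formulas, the part of $B_N$ of order zero is generated by the $F_{i,j}$ and $dF_{i,j}$, where
\begin{equation}\label{charpoly}
F(x,z)=\prod_{i=1}^N(x-x_i(z))=x^N+\sum_{i=1}^N\sum_{j\geq0}F_{i,j}x^{i-1}z^j.
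\end{equation}
The $F_{i,j}$ are the coordinates on the arc space $\fc_\infty$.

Let $S=\Spec\C[x,z]$, and let $\Omega(S)$ be its algebra of differential forms. For $\alpha\in\Omega(S)[z^{-1}]/\Omega(S)$, let $\alpha_i$ be the result of substituting $x_i(z)$ for $x$ and $\eta_i(z)+x_i'(z)dz$ for $dx$. For $n\geq0$, define an element of $H(\h)$ of order $n$ by
$$\tau_n(\alpha)=\sum_{i=1}^N\Res\ \alpha_i\,\big(y_i(z)+b_i(z)\,dz\big)^n.$$
Here $dz$ is odd, and $\Res$ extracts the coefficient of $z^{-1}dz$.

\begin{lemma}\label{tau}
The elements $\tau_n(\alpha)$ generate $B_N$, and $d\tau_n(\alpha)=\tau_n(d\alpha)$.
\end{lemma}

\begin{proof}
The derivation $d+dz\,\partial_z$ sends $x_i(z)$ to $\eta_i(z)+x_i'(z)dz$ and kills $y_i(z)+b_i(z)dz$. This gives the second claim. The values of $\tau_n$ on $x^az^{-j-1}dz$ and $x^az^{-j-1}$ are the coefficients of $z^j$ in
\begin{equation}\label{twotypes}
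\sum_i x_i(z)^ay_i(z)^n\qquad\text{and}\qquad n\sum_i x_i(z)^ay_i(z)^{n-1}b_i(z).
\end{equation}
Up to scalars, these are the restrictions of $\partial^jD_1^n\tr X^{a+n}$ and $\partial^jD_2D_1^{n-1}\tr X^{a+n}$. The forms just used, together with their differentials, span $\Omega(S)[z^{-1}]/\Omega(S)$.
\end{proof}

\subsection{Hilbert schemes}\label{facts}
Let $S^{[k]}$ be the Hilbert scheme of $k$ points in $S$. It is smooth of dimension $2k$. We use three known results.

(i) Let a two-dimensional torus act so that the functions $x$ and $z$ have weights $t$ and $q^{-1}$. The fixed points of $S^{[k]}$ are the subschemes $Z_\lambda$, for partitions $\lambda$ of $k$, where $\cO(Z_\lambda)$ has basis $x^{i-1}z^j$ with $0\leq j<\lambda_i$. The cotangent weights at $Z_\lambda$ are $q^at^{l+1}$ and $q^{-a-1}t^{-l}$, one pair for each box of $\lambda$ \cite[Chapter 5]{Na}.

(ii) For a closed subset $\Sigma$ of a smooth variety $W$, put
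$$\sH_\Sigma(W)=\bigoplus_{i,j}H^i_\Sigma(W,\Omega^j_W).$$
These groups have products, pullbacks, and pushforwards along maps which are proper on the supports. They satisfy the projection formula and smooth base change. There are cycle classes with supports, compatible with all these operations. In particular, proper correspondences act, compatibly with composition \cite[Sections 1--3]{CR}.

(iii) For a partition $\nu=(\nu_1,\dots,\nu_\ell)$ of $k$, let $\Gamma_\nu\subset S^\ell\times S^{[k]}$ be the closure of the set of $(s_1,\dots,s_\ell,Z)$ such that the $s_e$ are distinct and $Z$ has cycle $\sum\nu_es_e$. It is irreducible of dimension $k+\ell$, and proper over both factors. By de Cataldo and Migliorini \cite{dCM}, the diagonal of $S^{[k]}$ is a rational linear combination of the compositions $\Gamma_\nu\circ\Gamma_\nu^t$ in the Chow group of $S^{[k]}\times_{\Sym^kS}S^{[k]}$.

Let $\Lambda\subset S^{[k]}$ be the set of subschemes supported on the line $z=0$. We have $\sH_{\{z=0\}}(S)=\Omega(S)[z^{-1}]/\Omega(S)$. By (ii), (iii) and the K\"unneth formula, $\sH_\Lambda(S^{[k]})$ is spanned by the classes
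\begin{equation}\label{nakajima}
\Gamma_{\nu*}(\alpha^1\boxtimes\cdots\boxtimes\alpha^\ell),\qquad \alpha^e\in\Omega(S)[z^{-1}]/\Omega(S).
\end{equation}
They are the analogues, for these groups, of the classes of Nakajima and Grojnowski \cite{Na}.

\subsection{Spectral curves}
Fix $k\geq0$ and $m>k$. Let $M$ be the affine space of polynomials $F$ as on the right of \eqref{charpoly}, with $F_{i,j}=0$ for $j>m$. It maps to $\fc$ by $F\mapsto F(x,0)$. Define
$$\cZ=\{(F,Z)\in M\times S^{[k]}:\ F|_Z=0\}.$$
If $(F,Z)\in\cZ$, then $\cO(Z)$ is spanned by the $x^{i-1}z^j$ with $i\leq N$ and $j\leq m$. This is an open condition on $Z$, and under it $F|_Z=0$ is an affine-linear system of rank $k$ in $F$. So $\cZ$ is a bundle of affine spaces over an open subset of $S^{[k]}$, and is smooth. Let $\tilde\Lambda\subset\cZ$ be the preimage of $\Lambda$, and put
$$K=\sH_{\tilde\Lambda}(\cZ).$$
We grade $K$ by torus weights, and record the degree of forms by a variable $s$.

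\begin{lemma}\label{cells}
The $R$-module $K$ is flat, and the pullback $\Omega(M)\otimes\sH_\Lambda(S^{[k]})\to K$ is surjective. The character of $K$ is
\begin{equation}\label{charK}
\sum_{\substack{|\lambda|=k\\ \ell(\lambda)\leq N}}\ \prod_{\square\in\lambda}\frac{(1+sq^at^{l+1})(s+q^{a+1}t^l)}{(1-q^at^{l+1})(1-q^{a+1}t^l)}\ \prod_{i=1}^N\prod_{j=\lambda_i}^m\frac{1+sq^jt^{N-i+1}}{1-q^jt^{N-i+1}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\C^*$ act on ideals and on $M$ by the substitution $z\mapsto\epsilon z$. The points of $S^{[k]}$ and $\cZ$ with a limit as $\epsilon\to0$ are those of $\Lambda$ and $\tilde\Lambda$. The limit of $Z\in\Lambda$ has ideal $\bigoplus_jz^jg_j\C[x]$, where the $g_j$ are monic and $g_{j+1}$ divides $g_j$. The degrees of the $g_j$ are the column lengths of the Jordan type $\lambda$ of $z$ on $\cO(Z)$.

Thus the Jordan type stratifies $\Lambda$ and $\tilde\Lambda$ into Bia\l ynicki-Birula cells $\Lambda_\lambda$ and $\tilde\Lambda_\lambda$. They can be ordered so that each initial union is closed. The cell $\tilde\Lambda_\lambda$ is nonempty exactly when $\ell(\lambda)\leq N$. It is then a bundle of affine spaces over the space of tuples of monic polynomials
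$$(F(x,0)/g_0,\ g_0/g_1,\ g_1/g_2,\ \dots).$$
That space maps to $\fc$ by multiplication, which is finite and flat. So $\tilde\Lambda_\lambda$ is smooth, affine, and flat over $\fc$. Likewise $\Lambda_\lambda$ is smooth and affine.

The cotangent weights of $\cZ$ at $(x^N,Z_\lambda)$ are those of \ref{facts}(i), together with the weights $q^jt^{N-i+1}$ of the $F_{i,j}$ for $\lambda_i\leq j\leq m$. The conormal weights of the cell are those involving a negative power of $q$, namely the $k$ weights $q^{-a-1}t^{-l}$. So all the cells have codimension $k$, in $\cZ$ and in $S^{[k]}$.

Consider a smooth affine locally closed subvariety of codimension $k$ in a smooth variety, with normal bundle $\mathcal N$. The local cohomology of a coherent sheaf along it vanishes in degrees above $k$. For a vector bundle $\mathcal E$, it also vanishes below $k$. In degree $k$ it then has an exhaustive filtration whose quotients are the sections of $\mathcal E\otimes\det\mathcal N\otimes\Sym^n\mathcal N$, for $n\geq0$.

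Apply this to the cells $M\times\Lambda_\lambda$. It shows that $H^{k+1}_{M\times\Lambda}$ vanishes on all coherent sheaves on $M\times S^{[k]}$. Since restriction of forms to the closed subvariety $\cZ$ is a surjection of sheaves, it is surjective on $H^k_{M\times\Lambda}$.

Apply it next to the cells $\tilde\Lambda_\lambda$. It shows that $K$ is concentrated in cohomological degree $k$, and is filtered by modules of sections of vector bundles on these cells. This gives the surjectivity and the flatness. Each cell is contracted to $(x^N,Z_\lambda)$ by a one-parameter subgroup of the torus, so the character can be read off at that point. A cotangent weight $w$ along the cell contributes $(1+sw)/(1-w)$, and a conormal weight $w$ contributes $(s+w^{-1})/(1-w^{-1})$. This gives \eqref{charK}.
\end{proof}

Let $\h^{\mathrm{reg}}\subset\h$ consist of the matrices with distinct entries, and put $M^\circ=M\times_\fc\h^{\mathrm{reg}}$. Over $M^\circ$, the polynomial $F$ has $N$ roots in $\cO(M^\circ)[[z]]$. Send $x_{i,j}$ to the Taylor coefficients of these roots and $\eta_{i,j}$ to their differentials. This defines a homomorphism
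$$\pi:H(\h)\to\Omega(M^\circ)\otimes\C[y,b],$$
where $\C[y,b]$ is the free supercommutative algebra on the $y_{i,j}$ and $b_{i,j}$. For the rest of this section, we use the weights
\begin{equation}\label{geomweights}
x_{i,j}:\ tq^j,\qquad \eta_{i,j}:\ stq^j,\qquad y_{i,j}:\ sq^j,\qquad b_{i,j}:\ q^{j+1}.
\end{equation}
The map $\h^{\mathrm{reg}}\to\fc$ is \'etale. So after localizing to $\h^{\mathrm{reg}}$, the map $\pi$ is the quotient by the ideal generated by the $F_{i,j}$ and $dF_{i,j}$ with $j>m$. Hence $\pi$ is injective in $q$-degrees at most $m$.

\begin{lemma}\label{identify}
There is a graded $R$-linear injection $\Phi:K\to\Omega(M^\circ)\otimes\C[y,b]$ whose image is the image under $\pi$ of the part of $B_N$ of order $k$.
\end{lemma}

\begin{proof}
Since $K$ is flat, it embeds in $\cO(\h^{\mathrm{reg}})\otimes_RK$. This is the corresponding local cohomology of $\cZ\times_\fc\h^{\mathrm{reg}}$. Let
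$$C=\{F=0,\ \partial_xF\neq0\}\subset M^\circ\times S.$$
It is a smooth curve over $M^\circ$, \'etale over $M^\circ\times\bA^1$ by the coordinate $z$. Its locus $z=0$ consists of $N$ disjoint sections. The relative symmetric power $\cZ^\circ=\Sym^k(C/M^\circ)$ is an open neighborhood of the support in $\cZ\times_\fc\h^{\mathrm{reg}}$. The support is a disjoint union of sections, indexed by $\mu\in\mathbb Z_{\geq0}^N$ with $|\mu|=k$. Along the section $\mu$, the formal neighborhood agrees with that of $M^\circ\times\{0\}$ in $M^\circ\times\prod_i\Sym^{\mu_i}\bA^1$.

Let $\omega$ be the even formal differential form, with coefficients in $\C[y,b]$, given on this neighborhood by
$$\omega=\prod_{i=1}^N\prod_{e=1}^{\mu_i}\big(y_i(z_{i,e})+b_i(z_{i,e})\,dz_{i,e}\big).$$
By Solomon's theorem \cite{So}, the forms on $\Sym^n\bA^1$ are exactly the symmetric forms on $\bA^n$. So the coefficients of the monomials in $y,b$ occurring in $\omega$ are a basis for the forms on $\prod_i\Sym^{\mu_i}\bA^1$. Define
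$$\Phi(\kappa)=\Res(\kappa\wedge\omega),$$
where $\Res$ is the pushforward to $M^\circ$, that is, the Grothendieck residue. The formula makes sense because $\kappa$ is killed by a power of the ideal of the support. By local duality, $\Phi$ identifies $\cO(\h^{\mathrm{reg}})\otimes_RK$ with the part of $\Omega(M^\circ)\otimes\C[y,b]$ of order $k$. It is $\Omega(M)$-linear and respects the weights \eqref{geomweights}.

It remains to evaluate $\Phi$ on the pullbacks of the classes \eqref{nakajima}. Let $\rho:\cZ^\circ\to S^{[k]}$ be the projection. Let $C^\ell$ be the fiber power over $M^\circ$, with its maps
$$\iota:C^\ell\to S^\ell,\qquad \sigma:C^\ell\to\cZ^\circ,\qquad \sigma(s_1,\dots,s_\ell)=\sum_e\nu_es_e.$$
The variety $C^\ell$ is smooth, and it is irreducible because a general $F$ is irreducible. The closed embedding $(\iota,\sigma)$ identifies it with the set-theoretic preimage of $\Gamma_\nu$ in $S^\ell\times\cZ^\circ$. This preimage has codimension $k+\ell$, which is the codimension of $\Gamma_\nu$. Therefore
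$$(1\times\rho)^*[\Gamma_\nu]=m_\nu[C^\ell]$$
for a positive integer $m_\nu$. By base change and the projection formula, $\rho^*\Gamma_{\nu*}\alpha=m_\nu\,\sigma_*\iota^*\alpha$ for $\alpha=\alpha^1\boxtimes\cdots\boxtimes\alpha^\ell$. Applying the projection formula again,
$$\Phi(\rho^*\Gamma_{\nu*}\alpha)=m_\nu\Res(\iota^*\alpha\wedge\sigma^*\omega).$$

The support of $\iota^*\alpha$ consists of sections indexed by $(i_1,\dots,i_\ell)\in\{1,\dots,N\}^\ell$. Along such a section,
$$\sigma^*\omega=\prod_{e=1}^\ell\big(y_{i_e}(z_e)+b_{i_e}(z_e)\,dz_e\big)^{\nu_e},$$
and $\alpha^e$ pulls back to the form $\alpha^e_{i_e}$ used in the definition of $\tau_n$. Summing over the sections, we obtain
$$\Phi(\rho^*\Gamma_{\nu*}\alpha)=\pm m_\nu\,\pi\big(\tau_{\nu_1}(\alpha^1)\cdots\tau_{\nu_\ell}(\alpha^\ell)\big).$$
By Lemma \ref{cells}, the classes on the left span $\Phi(K)$ over $\Omega(M)$. By Lemma \ref{tau}, the products on the right span the part of $B_N$ of order $k$ over the part of order zero. The latter is mapped by $\pi$ onto $\Omega(M)$.
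\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Fix the order $k$ and the degrees in $q$ and $s$, and take $m$ large. By Lemma \ref{identify}, the corresponding summand of $B_N$ is isomorphic to a summand of $K$, so it is flat over $R$. Its $t$-grading is bounded below, so it is free. In order $k$, the weights \eqref{geomweights} become the weights \eqref{weights} after we multiply by $(u/s)^k$ and put $s=vq/t$. Making this change in \eqref{charK}, letting $m\to\infty$, and summing over $k$ gives \eqref{series}.
\end{proof}

\section{The cases $G=\mathrm{GL}_1$ and $G=\mathrm{GL}_2$}

We first recall the Euler characteristic of $H_N$, following \cite{Ha}.

\begin{lemma}\label{euler}
The Poincar\'e series of $H_N$ agrees with $\cP_N$ at $v=-1$.
\end{lemma}

\begin{proof}
The differential $Q_1$ preserves the degrees in $q,t,u$ and raises the ghost number by one. By \eqref{weights} and the Weyl integration formula, the value at $v=-1$ is the constant term in $w_1,\dots,w_N$ of
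$$\frac1{N!}\,\frac{(q;q)_\infty^N}{(t;q)_\infty^N}\ \prod_{i\neq j}\frac{(w_i/w_j;q)_\infty}{(tw_i/w_j;q)_\infty}\ \prod_{i,j}\frac{(tuw_i/w_j;q)_\infty}{(uw_i/w_j;q)_\infty}.$$
By the Cauchy identity for Macdonald polynomials, the last product equals $\sum_\lambda u^{|\lambda|}P_\lambda(w)Q_\lambda(w^{-1})$. The product before it is the weight function of Macdonald's constant term scalar product $\langle\,,\rangle'$. His norm formula \cite[VI.4 and VI.9]{Mac} states that, for $\ell(\lambda)\leq N$,
$$\frac{(q;q)_\infty^N}{(t;q)_\infty^N}\,\langle P_\lambda,Q_\lambda\rangle'=\prod_{i=1}^N\frac{(q^{\lambda_i+1}t^{N-i};q)_\infty}{(q^{\lambda_i}t^{N-i+1};q)_\infty}.$$
The product over boxes in \eqref{series} equals $1$ at $v=-1$, so the two series agree.
\end{proof}

\begin{thm}\label{smallrank}
For $N=1$ and $N=2$, we have $T_N=H_N$, and restriction is an isomorphism $H_N\cong B_N$.
\end{thm}

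\begin{proof}
For $N=1$ the differential is zero, and the classes \eqref{traces} include $X,Y,b,\eta$.

For $N=2$, we first show that $H(\fsl_2)$ vanishes in odd length. The length of a monomial is congruent modulo $2$ to its ghost number plus twice its conformal weight. So the parity of the length splits $\cV(\fsl_2)$ as a filtered $R$-module. Let $\cV^-$ be the summand of odd length. By Theorem \ref{hodge}, $\gr\cV^-$ is the part of $H(\fsl_2)$ of odd length.

The Weyl group of $\fsl_2$ acts on the Cartan subalgebra by $-1$, so every class of odd length restricts to zero there. By Lemma \ref{levi}, applied to the Cartan subalgebra, such a class is $R$-torsion. By induction on the order, $\cV^-$ is torsion. Lemma \ref{torsionfree} now gives $\cV^-=0$.

It follows that the coefficient of $q^nt^iu^k$ in the Euler characteristic of $H(\fsl_2)$ is $(-1)^{i+k}$ times the dimension in that weight. The same holds for the subquotient $B'$ obtained by restricting $T(\fsl_2)$ to the Cartan subalgebra. By \eqref{center}, we have $H_2=H(\fsl_2)\otimes H(\fz)$ and $B_2=B'\otimes H(\fz)$. Theorem \ref{free} and Lemma \ref{euler} then show that $H(\fsl_2)$ and $B'$ have the same Euler characteristic. Hence they have the same dimension in each weight. This forces $T(\fsl_2)=H(\fsl_2)\cong B'$.
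\end{proof}

\section{The cases $G=\mathrm{GL}_N$ and $G=\mathrm{SL}_N$}

\begin{thm}\label{main}
For every $N\geq1$, the cohomology $H_N=H^*(\gl_N\otimes A,\gl_N)$ has the following properties.
\begin{enumerate}
\item It is generated as a differential algebra by the $2N(N+1)$ single trace classes described after \eqref{traces}.
\item The restriction $H_N\to H(\h)$ is injective, with image $B_N$.
\item It is a free module over $R=\cO(\gl_N)^{\mathrm{GL}_N}$.
\item Its Poincar\'e series is the series $\cP_N$ of \eqref{series}.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorems \ref{free} and \ref{smallrank}, we may assume $N\geq3$. Since $B_N$ is free, the restriction $T_N\to B_N$ has a graded $R$-linear section
$$\psi:B_N\to T_N\subset H_N.$$
All four statements follow from Theorem \ref{free} once we know that $\psi$ is surjective.

We first show that $\psi$ is bijective in codimension one. Take $\fl=\gl_2\oplus\gl_1^{\oplus(N-2)}$ in Lemma \ref{levi}. By Theorem \ref{smallrank}, restriction identifies $H(\fl)$ with $B_\fl=B_2\otimes B_1^{\otimes(N-2)}\subset H(\h)$. Hence $R'\otimes_RH_N$ is identified with the subalgebra $R'B_\fl$ of a localization of $H(\h)$. Under this identification, $1\otimes\psi$ is the multiplication map
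$$R'\otimes_RB_N\to R'B_\fl.$$

We claim that this map is onto. Since $R'$ is \'etale over $R$, its image $R'B_N$ contains the functions on the arc space of $\Spec R'$, and is stable under $d$. Let $I\subset\{1,\dots,N\}$ be one of the blocks of $\fl$. The factors of the characteristic polynomial are coprime over $R'$. So there is a polynomial $e(x)\in R'[x]$ with $e(x_i)=1$ for $i\in I$ and $e(x_i)=0$ for $i\notin I$. Evaluating its coefficients on arcs gives $e(x,z)\in(R'B_N)[[z]][x]$, and
$$\sum_{i\in I}x_i(z)^ay_i(z)^n=\sum_{i=1}^Ne(x_i(z),z)\,x_i(z)^ay_i(z)^n.$$
The Taylor coefficients of the right side lie in $R'B_N$. The same argument applies to the second series in \eqref{twotypes}. These coefficients and their images under $d$ generate $B_\fl$, which proves the claim.

The image of $\Spec R'$ in $\fc$ consists of the polynomials with at least $N-1$ distinct roots, and its complement has codimension two. By faithful flatness, $\psi_\fp$ is surjective for every prime $\fp\subset R$ of height one. It is injective because $\psi$ is a section.

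We now pass to the vertex algebra $\cV=\cV(\gl_N)$. Choose a homogeneous $R$-basis of $B_N$. By Theorem \ref{hodge}, the image under $\psi$ of each basis element lifts to an element of $\cV$ of the same order and conformal weight. This defines a filtered $R$-linear map
$$\tilde\psi:B_N\to\cV,\qquad \gr\tilde\psi=\psi.$$
The filtrations are exhaustive and bounded below, so $\tilde\psi_\fp$ is bijective for every $\fp$ of height one. By Lemma \ref{torsionfree}, $\cV$ embeds in $\operatorname{Frac}(R)\otimes_R\cV$. Inside that vector space,
$$\cV\subset\bigcap_\fp\cV_\fp=\bigcap_\fp\tilde\psi(B_N)_\fp=\tilde\psi(B_N).$$
The last equality holds because $\tilde\psi(B_N)$ is free and $R$ is normal.

Thus $\tilde\psi$ is bijective. So $B_N$, $\cV$ and $H_N=\gr\cV$ have the same finite dimension in each conformal weight. The injective map $\psi$ is therefore surjective.
\end{proof}

\begin{cor}
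Statements (1)--(4) hold for $\fsl_N$, with the traces $\tr X^a$ for $2\leq a\leq N$, with the image of $T(\fsl_N)$ in place of $B_N$, and with Poincar\'e series $\cP_N/\cP_1$. The restriction maps
$$H(\gl_{N+1})\to H(\gl_N),\qquad H(\fsl_{N+1})\to H(\fsl_N)$$
are surjective. Hence the Schur sector has no fortuitous classes for these Lie algebras.
\end{cor}

\begin{proof}
The first claim follows from \eqref{center}. The second holds because each single trace \eqref{traces} restricts to the trace given by the same formula.
\end{proof}

We can now return to the vertex algebra. The classes \eqref{traces} lift to $\cV$ by the same formulas. For fixed charge and ghost number, the order of a monomial determines its length. So our filtration is a reindexing of the filtration by length, which is called the $R$-filtration in physics.

\begin{cor}
Let $\cV=\cV(\gl_N)$. Each $\cV_{(k)}$ is spanned by the normally ordered monomials in the fields \eqref{traces} and their derivatives whose orders add up to at most $k$. If $\cV_{h,m,g}$ is the subspace of conformal weight $h$, charge $m$ and ghost number $g$, then
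$$\sum_{h,m,g}\dim\cV_{h,m,g}\ q^hw^mv^g=\cP_N\big|_{t=q^{1/2}w,\ u=q^{1/2}w^{-1}}.$$
The same holds for $\cV(\fsl_N)$, with $\cP_N/\cP_1$ in place of $\cP_N$.
\end{cor}

\begin{proof}
Both claims follow from Theorems \ref{hodge} and \ref{main}. For the first, use the reconstruction argument of \cite[Lemma 3.1]{LSS}: express the symbol of an element of $\cV_{(k)}$ in the generators, subtract a normal ordering of this expression, and induct on $k$.
\end{proof}

In particular, these fields strongly generate $\cV(\fsl_N)$, which is the theorem of \cite{He}.

\begin{remark}
The parts of Theorem \ref{main} with $u=0$ and $q=0$ recover the results of \cite{FGT} and \cite{LNY} mentioned in the introduction, in type $A$. As $N\to\infty$, comparing \eqref{series} with the free algebra on single traces gives the $(q,t)$-analogue of the Nekrasov--Okounkov formula \cite{RW}. For finite $N$, exchanging $\theta_1$ and $\theta_2$ shows that $\cP_N$ is symmetric in $t$ and $u$, which is not visible from \eqref{series}.
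\end{remark}

The last step in the proof of Theorem \ref{main} applies to any reductive $\g$. What is missing outside type $A$ is a free $R$-submodule of $H(\g)$ which agrees with it in codimension one. We do not know whether $H(\g)$ is free over $\cO(\g)^G$ in general, or whether its restriction to a Cartan subalgebra is always injective.

\end{document}
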